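\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tcolorbox}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}[1]{\mathbf{1}\left[#1\right]}
\newcommand{\row}{\mathrm{row}}
\newcommand{\col}{\mathrm{col}}

\title{Sparsifying and Approximating Submodular Functions\\ Beyond Monotonicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
There are two standard ways to compress a submodular function on $n$ elements. If it is a sum of many terms, one can sparsify it by keeping a few reweighted terms. If it is given by an oracle, one can approximate it on all sets after polynomially many queries. Both tasks are understood up to logarithmic factors for monotone functions. For general non-negative submodular functions, the known bounds were far apart: between $n^2$ and $n^3$ terms for a sparsifier, and between roughly $\sqrt n$ and $n^2$ for the approximation factor.

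We close both gaps up to one logarithmic factor. Every sum of non-negative submodular functions has a $(1\pm\eps)$-sparsifier with $O(n^2\log n/\eps^2)$ terms, and every non-negative submodular function can be approximated everywhere within a factor of $2(n+1)$. Both constructions run in polynomial time. They rest on one inequality, which combines the marginals along $n$ different chains of sets into a single lower bound on the function.

In the other direction, $\Omega(n^2/\eps^2)$ terms are necessary for $\eps\ge n^{-1/2}$, and polynomially many value queries cannot achieve a factor of $o(n/\log n)$.
\end{abstract}

\section{Introduction}

Sparsification asks how much of an objective function can be thrown away without changing its values. The model result is due to Bencz\'ur and Karger \cite{BK96}. The cut function of a graph on $n$ vertices is a sum with one term per edge, and a reweighted sum of $O(n\log n/\eps^2)$ of these terms preserves every value up to a factor of $1\pm\eps$. Each term is submodular, and the theorem extends to sums of submodular functions of two kinds. If all terms are symmetric \cite{JLLS23}, or all terms are monotone \cite{KPS24}, then $\widetilde O(n/\eps^2)$ terms suffice.

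Many objectives are of neither kind. Examples include cuts in directed graphs and hypergraphs, and hyperedge penalties in which different vertices play different roles. For such sums near-linear size is impossible: no arc of a complete bipartite digraph can be dropped, so $\Omega(n^2)$ terms may be needed. Kenneth and Krauthgamer \cite{KK24} proved that $O(n^3/\eps^2)$ terms always suffice. To our knowledge, the correct exponent has remained open.

\paragraph{Approximation Everywhere.} A second compression problem has a similar history. An algorithm makes polynomially many value queries to a function $f$. It must then output a function $g$ with $g(S)\le f(S)\le\alpha\, g(S)$ for every set $S$. For monotone submodular $f$, the best factor $\alpha$ is $\widetilde\Theta(\sqrt n)$ \cite{GHIM09,SF11}. For general non-negative submodular $f$, the best upper bound we know of is $O(n^2)$ \cite{DDSSS13}, and the best lower bound is the $\Omega(\sqrt{n/\log n})$ of \cite{SF11}.

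\medskip

The two general upper bounds use the same data. For each ordered pair $(u,v)$, they record the least value of a set that contains $u$ and avoids $v$. The next example shows what this data misses.

\begin{tcolorbox}
\begin{example}\label{ex:gap}
Let the ground set be $U\cup W$, with $|U|=|W|=k$. For a set $S$, write $A=S\cap U$ and $B=W\setminus S$. The functions
\[
\ind{A\ne\emptyset \text{ and } B\neq\emptyset},\qquad \min\{|A|,|B|\},\qquad |A|\cdot|B|
\]
are all submodular.
\begin{itemize}
\item They have the same pairwise data: $1$ if $u\in U$ and $v\in W$, and $0$ otherwise. Yet their values at $S=U$ are $1$, $k$ and $k^2$.
\item Now fix $u\in U$, and consider the cost of separating $u$ from a whole subset of $W$. Separating it from all of $W$ costs $1$, $1$ and $k$, respectively. Each of these is within a factor of $k$ of the value at $S=U$.
\end{itemize}
\end{example}
\end{tcolorbox}

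The cost of separating one element from a set is a \emph{monotone} submodular function of that set, so it is far easier to handle than $f$. This leads to our question: \emph{how much of a general submodular function is determined by these monotone functions, and how can they be combined?}

\subsection{Our Contribution and Techniques}

Our construction resembles the device that Ezra, Leonardi and Russo \cite[Lemma 4.3]{ELR24} use to compute optimal inspection schemes, which goes back to Lov\'asz \cite{Lovasz83}. To cover elements with prescribed marginals at minimum submodular cost, one sorts the marginals and uses the resulting chain of nested sets. The chain depends only on the sorted order, so one chain serves many problems at once.

We assign a chain to every element $u$. It is the chain of level sets of the most evenly spread base $x_u$ of the monotone function attached to $u$. Different elements receive different chains, so their marginals cannot simply be added. Our main lemma (Theorem~\ref{thm:chains}) shows that they can still be combined:
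\[
f(S)\ \ge\ \sum_{v\notin S}\ \max_{u\in S}\ x_{uv}\qquad\text{for every set } S .
\]
The proof telescopes along a new chain, built from $S$, that switches between the chains of different elements. Both of our algorithms follow from this inequality.

\medskip
\noindent\textbf{Main Result 1 (Theorem~\ref{thm:sparse}):} Every sum of non-negative submodular functions has a $(1\pm\eps)$-sparsifier with $O(n^2\log n/\eps^2)$ terms. It can be found in randomized polynomial time using value queries.
\medskip

We sample each term with probability proportional to its cost along $2n$ chains: one for each element, for the sum and for its complement. These costs are values of Lov\'asz extensions, and they add up to $O(n^2)$. The importance scores of \cite{KK24} have the same total, and their extra factor of $n$ comes from a union bound over all $2^n$ sets. Our inequality shows that, at each level of accuracy, the values of all terms on $S$ are determined by a few elements of the ground set. We therefore need a union bound only over these short descriptions.

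\medskip
\noindent\textbf{Main Result 2 (Theorem~\ref{thm:sparse-lb}):} Some sums need $\Omega(\min\{n^3,n^2/\eps^2\})$ terms in every $(1\pm\eps)$-sparsifier, even though each term depends on only three elements.
\medskip

This bound is included to show that the dependence on $\eps$ is also right. It applies a standard argument for graphs once per element.

We then turn to a single function. The inequality above and its mirror image give two lower bounds on $f(S)$. We show that their sum is never too small, by removing elements alternately from $S$ and from its complement.

\medskip
\noindent\textbf{Main Result 3 (Theorem~\ref{thm:everywhere}):} Every non-negative submodular function can be approximated everywhere within a factor of $2(n+1)$, in deterministic polynomial time using value queries.

\medskip
\noindent\textbf{Main Result 4 (Theorem~\ref{thm:everywhere-lb}):} With $q$ value queries, no randomized algorithm approximates every non-negative submodular function within a factor of $o(n/\log q)$.
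\medskip

The hard instance lowers the second function of Example~\ref{ex:gap} near a hidden set, in a way that a fixed query is very unlikely to detect.

\subsection{Related Work}

\paragraph{Sparsifying Submodular Sums.} Rafiey and Yoshida \cite{RY22} gave sparsifiers whose size depends on the number of vertices of the base polytopes of the terms. The general bound of $O(n^3/\eps^2)$ is from \cite{KK24}. Jambulapati, Lee, Liu and Sidford \cite{JLLS23} treat symmetric terms through the sparsification of sums of norms. Khanna, Putterman and Sudan \cite{KPS24} reduce monotone terms to symmetric ones.

\paragraph{Directed Hypergraphs.} For this special case, Oko, Sakaue and Tanigawa \cite{OST23} obtained $\widetilde O(n^2/\eps^2)$ terms and a lower bound of $\Omega(n^2/\eps)$. The upper bound was improved to $O(n^2\log n/\eps^2)$ in \cite{KPS24}. Main Result 1 gives the same bound for arbitrary non-negative submodular terms. Union bounds over several scales are common in this literature \cite{OST23,JLLS23}, and ours is of the same kind. Setting sampling rates from a decomposition by density parallels the edge strengths of \cite{BK96} and their extension by Quanrud \cite{Quanrud24}.

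\paragraph{Approximating Submodular Functions.} Goemans, Harvey, Iwata and Mirrokni \cite{GHIM09} achieve a factor of $O(\sqrt n\log n)$ for monotone functions. Devanur, Dughmi, Schwartz, Sharma and Singh \cite{DDSSS13} approximate general functions by cut functions of directed graphs within $O(n^2)$, and show that directed graphs cannot do better. Our approximation uses directed hypergraphs. Hiding a random set is the usual route to query lower bounds \cite{GHIM09,SF11,ELR24}, and we follow it.

\paragraph{Chains and Bases.} The evenly spread base is Fujishige's lexicographically optimal base \cite{Fujishige80}. The two-argument functions of Section~\ref{sec:model} obey the axioms familiar from Schrijver's linking systems \cite{Schrijver79}. The paper \cite{ELR24} concerns contract design and considers neither of our problems.

\section{Model}\label{sec:model}

Let $V$ be a set of $n$ elements. A function $f:2^V\to\R_{\ge0}$ is \emph{submodular} if $f(S)+f(T)\ge f(S\cup T)+f(S\cap T)$ for all $S,T\subseteq V$. All submodular functions that we sparsify or approximate are non-negative. For a vector $z$ we write $z(B)=\sum_{v\in B}z_v$, and we write $u$ for $\{u\}$.

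Let $F=\sum_{e=1}^m f_e$ be a sum of submodular functions. A \emph{$(1\pm\eps)$-sparsifier} of $F$ is a vector $w\in\R^m_{\ge0}$ such that
\[
\Big|\sum_e w_ef_e(S)-F(S)\Big|\le\eps F(S)\qquad\text{for all } S\subseteq V .
\]
Its \emph{size} is the number of non-zero weights. A function $g$ is an \emph{$\alpha$-approximation} of $f$ if $g(S)\le f(S)\le\alpha\, g(S)$ for all $S$.

Call $f$ \emph{normalized} if $f(\emptyset)=f(V)=0$. Two extra elements reduce both problems to this case.

\begin{observation}\label{obs:normal}
Let $V^+=V\cup\{s,t\}$, where $s$ and $t$ are new elements. Set $f^+(\emptyset)=f^+(V^+)=0$, and $f^+(T)=f(T\cap V)$ for all other $T\subseteq V^+$. Then $f^+$ is normalized and submodular, and $f^+(S\cup\{s\})=f(S)$ for all $S\subseteq V$.
\end{observation}
\begin{proof}
The function $T\mapsto f(T\cap V)$ is submodular. The submodular inequality is trivial for comparable sets. For incomparable sets, $\emptyset$ and $V^+$ can appear only on its right-hand side, so lowering their values preserves it.
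\end{proof}

Thus a sparsifier of $\sum_e f_e^+$ is a sparsifier of $\sum_e f_e$, and an $\alpha$-approximation of $f^+$ yields one of $f$.

\paragraph{Linking Functions.} A \emph{linking function} assigns a number $K(A,B)\ge0$ to every ordered pair of disjoint subsets of $V$, subject to three conditions:
\begin{itemize}
\item[(L1)] $K(A,\emptyset)=K(\emptyset,B)=0$;
\item[(L2)] $K$ is non-decreasing in each argument;
\item[(L3)] $K(A,B)+K(A',B')\ge K(A\cup A',B\cap B')+K(A\cap A',B\cup B')$.
\end{itemize}
Sums of linking functions are linking functions, and so is the transpose $(A,B)\mapsto K(B,A)$. The \emph{connectivity} of a normalized submodular function $f$ is
\[
\kappa(A,B)=\min\{f(T): A\subseteq T\subseteq V\setminus B\}.
\]
Note that $\kappa(S,V\setminus S)=f(S)$.

\begin{observation}\label{obs:linking}
The connectivity $\kappa$ is a linking function. Moreover, every linking function $K$ has the following properties.
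\begin{enumerate}
\item With either argument fixed, $K$ is monotone, submodular and subadditive in the other.
\item If $u\in A$ and $B'\subseteq B$, then $K(A,B)-K(A,B')\ge K(u,B)-K(u,B')$.
\end{enumerate}
\end{observation}
\begin{proof}
For $\kappa$, (L1) follows by taking $T=V$ or $T=\emptyset$, and (L2) is immediate. Suppose $T$ and $T'$ attain $\kappa(A,B)$ and $\kappa(A',B')$. Then $T\cup T'$ is feasible for $(A\cup A',B\cap B')$, and $T\cap T'$ is feasible for $(A\cap A',B\cup B')$. This gives (L3).

Submodularity in one argument is (L3) with $A'=A$ or $B'=B$. Subadditivity then follows from non-negativity. Part 2 is (L3) for the pairs $(A,B)$ and $(u,B')$.
\end{proof}

\paragraph{Oracles.} Each function is accessed by value queries, which return rational numbers. Running times are polynomial in $n$, $m$ and the encoding lengths of these numbers and of $\eps$. A submodular function can be minimized in polynomial time in this model \cite{IFF01}. One such minimization computes a value of $\kappa$.

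\section{Chains of Marginals}\label{sec:chains}

This section proves the inequality behind both algorithms. We first recall the base that defines our chains. Appendix~\ref{app:omitted} contains a short proof.

\begin{lemma}[Fujishige \cite{Fujishige80}]\label{lem:balanced}
Let $\rho:2^W\to\R_{\ge0}$ be monotone and submodular, with $\rho(\emptyset)=0$. One can compute in polynomial time a vector $z\in\R^W_{\ge0}$ such that
\begin{enumerate}
\item $z(B)\le\rho(B)$ for every $B\subseteq W$;
\item $z(L)=\rho(L)$ for every set of the form $L=\{v: z_v\le\eta\}$, where $\eta\in\R$.
\end{enumerate}
\end{lemma}

We call such a vector \emph{balanced} for $\rho$. The set $L=\{v:z_v<\eta\}$ is also of the form in part 2. Hence, for every $L'\subseteq L$ and every $B$ disjoint from $L$, submodularity gives
\begin{equation}\label{eq:marginal}
\rho(L'\cup B)-\rho(L')\ \ge\ \rho(L\cup B)-\rho(L)\ \ge\ z(L\cup B)-z(L)\ =\ z(B).
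\end{equation}

\begin{definition}\label{def:profile}
Let $K$ be a linking function. For each $u\in V$, let $(x_{uv})_{v\ne u}$ be balanced for $K(u,\cdot)$. For each $v\in V$, let $(y_{uv})_{u\neq v}$ be balanced for $K(\cdot,v)$. We call $x$ and $y$ the \emph{profiles} of $K$. For a set $S$ other than $\emptyset$ and $V$, the \emph{load} of an element is
\[
\ell_S(v)=\max_{u\in S}x_{uv}\quad\text{for } v\notin S,\qquad\qquad \ell_S(u)=\max_{v\notin S}y_{uv}\quad\text{for } u\in S .
\]
\end{definition}

\begin{theorem}\label{thm:chains}
For every linking function $K$ and every set $S$ other than $\emptyset$ and $V$,
\[
\sum_{v\notin S}\ell_S(v)\le K(S,V\setminus S)\qquad\text{and}\qquad\sum_{u\in S}\ell_S(u)\le K(S,V\setminus S).
\]
\end{theorem}
\begin{proof}
The second inequality is the first one for the transpose of $K$ and the set $V\setminus S$. We prove the first.

Fix a linear order on $S$. For $v\notin S$, let $p(v)$ be the \emph{last} element $u\in S$ with $x_{uv}=\ell_S(v)$. Group the elements of $V\setminus S$ by the label $(\ell_S(v),p(v))$, and sort the labels in increasing lexicographic order. Let $B_1,\dots,B_r$ be the groups in this order, and let $(\eta_i,u_i)$ be the label of $B_i$. Write $C_i=B_1\cup\dots\cup B_i$, with $C_0=\emptyset$.

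We claim that
\[
x_{u_iv}=\eta_i\ \text{ for } v\in B_i,\qquad\qquad x_{u_iv}<\eta_i\ \text{ for } v\in C_{i-1}.
\]
The first statement is the definition of the label. For the second, let $v\in C_{i-1}$. If $\ell_S(v)<\eta_i$, then $x_{u_iv}\le \ell_S(v)<\eta_i$. Otherwise $\ell_S(v)=\eta_i$ and $p(v)$ comes before $u_i$. Since $p(v)$ is the last maximizer, $u_i$ is not a maximizer, and again $x_{u_iv}<\eta_i$.

By the claim, \eqref{eq:marginal} applies to $\rho=K(u_i,\cdot)$ with $\eta=\eta_i$, $L'=C_{i-1}$ and $B=B_i$. Together with part 2 of Observation~\ref{obs:linking}, it gives
\[
K(S,C_i)-K(S,C_{i-1})\ \ge\ K(u_i,C_i)-K(u_i,C_{i-1})\ \ge\ \eta_i|B_i|\ =\ \sum_{v\in B_i}\ell_S(v).
\]
Summing over $i$ proves the theorem, since $K(S,C_0)=0$ and $C_r=V\setminus S$.
\end{proof}

\section{Sparsifiers: General Submodular Terms}\label{sec:sparse}

\begin{theorem}\label{thm:sparse}
Let $f_1,\dots,f_m:2^V\to\R_{\ge0}$ be submodular, and let $\eps\in(0,1]$. Then $F=\sum_ef_e$ has a $(1\pm\eps)$-sparsifier of size $O(n^2\log n/\eps^2)$. A randomized polynomial-time algorithm finds one with probability at least $1-1/n$.
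\end{theorem}

By Observation~\ref{obs:normal}, we assume throughout this section that all terms are normalized and that $n\ge2$. Let $\kappa_e$ be the connectivity of $f_e$, and put $K=\sum_e\kappa_e$. Then $K$ is a linking function with $K(S,V\setminus S)=F(S)$. Let $x$ and $y$ be its profiles. We measure each term along the chains that these profiles define.

\begin{definition}\label{def:score}
Fix $u\in V$. Let $\eta_1<\dots<\eta_r$ be the distinct positive values among the $x_{uv}$, and let $\eta_0=0$. For $0\le i\le r$, put $L_i=\{v\neq u: x_{uv}\le\eta_i\}$. Define
\[
\tau^{\row}_{e,u}=\sum_{i=1}^r\frac{\kappa_e(u,L_i)-\kappa_e(u,L_{i-1})}{\eta_i},\qquad\qquad \tau_e^{\row}=\sum_{u\in V}\tau^{\row}_{e,u}.
\]
Define $\tau_e^{\col}$ in the same way from $y$ and the transpose of $\kappa_e$. The \emph{score} of term $e$ is $\tau_e=\tau_e^{\row}+\tau_e^{\col}$.
\end{definition}

The number $\tau^{\row}_{e,u}$ is the Lov\'asz extension of $\kappa_e(u,\cdot)$ at the vector with entries $1/x_{uv}$, ignoring coordinates where $x_{uv}=0$. In other words, it is the cost of the chain with these marginals. All terms share the same chain, which makes the scores easy to add up.

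\begin{lemma}\label{lem:score}
The scores satisfy $\sum_e\tau_e\le 2n^2$. Moreover, for every $e$ and all non-empty disjoint sets $A,B$,
\[
\kappa_e(A,B)\le\tau_e^{\row}\max_{u\in A,\,v\in B}x_{uv}\qquad\text{and}\qquad \kappa_e(A,B)\le\tau_e^{\col}\max_{u\in A,\,v\in B}y_{uv}.
\]
\end{lemma}
\begin{proof}
By symmetry it suffices to treat $x$ and $\tau^{\row}$. Fix $u$. By Lemma~\ref{lem:balanced}, $K(u,L_i)=\sum_{v\in L_i}x_{uv}$ for every $i$. Hence
\[
\sum_e\tau^{\row}_{e,u}=\sum_{i=1}^r\frac{K(u,L_i)-K(u,L_{i-1})}{\eta_i}=\sum_{i=1}^r|L_i\setminus L_{i-1}|\le n-1 .
\]
Summing over $u$ gives $\sum_e\tau_e^{\row}\le n^2$.

Next, $K(u,L_0)=0$, so $\kappa_e(u,L_0)=0$ for every $e$. Suppose $u\notin B$, and let $\eta_j=\max_{v\in B}x_{uv}$. Then $B\subseteq L_j$, and
\[
\kappa_e(u,B)\le\kappa_e(u,L_j)=\sum_{i=1}^j\big(\kappa_e(u,L_i)-\kappa_e(u,L_{i-1})\big)\le\eta_j\,\tau^{\row}_{e,u}.
\]
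Subadditivity gives $\kappa_e(A,B)\le\sum_{u\in A}\kappa_e(u,B)$, which completes the proof.
\end{proof}

In particular, if $\tau_e=0$, then $\kappa_e$ and $f_e$ are identically zero. We discard such terms.

\subsection{Algorithm}

\paragraph{Step 1: Computing the chains.} Compute the profiles $x$ and $y$ of $K$ by applying Lemma~\ref{lem:balanced} to the $2n$ functions $K(u,\cdot)$ and $K(\cdot,v)$.

\paragraph{Step 2: Scoring the terms.} Compute every $\tau_e$ from Definition~\ref{def:score}.

\paragraph{Step 3: Sampling.} Let $R=\lceil192\ln(4n)/\eps^2\rceil$ and $p_e=\min\{1,R\tau_e\}$. Independently for each $e$, set $w_e=1/p_e$ with probability $p_e$, and $w_e=0$ otherwise.

\paragraph{Step 4: Output.} Return $w$.

\subsection{Proof of Theorem~\ref{thm:sparse}}

\paragraph{Correctness.} The first lemma says that the elements of large load determine the values of all terms at once, up to a small error.

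\begin{lemma}\label{lem:heavy}
Let $S\neq\emptyset,V$, let $\eta>0$, and let $H=\{v\in V:\ell_S(v)\ge\eta\}$. Then, for every $e$,
\[
0\le f_e(S)-\kappa_e(H\cap S,\,H\setminus S)\le\eta\,\tau_e .
\]
\end{lemma}
\begin{proof}
Write $B=V\setminus S$, so that $f_e(S)=\kappa_e(S,B)$. The left inequality is (L2). For the right one, subadditivity in each argument and (L2) give
\[
\kappa_e(S,B)\le\kappa_e(S\cap H,B\cap H)+\kappa_e(S\setminus H,B)+\kappa_e(S,B\setminus H).
\]
If $u\in S\setminus H$ and $v\in B$, then $y_{uv}\le\ell_S(u)<\eta$. If $u\in S$ and $v\in B\setminus H$, then $x_{uv}\le \ell_S(v)<\eta$. By Lemma~\ref{lem:score}, the last two summands are therefore at most $\eta\tau_e^{\col}$ and $\eta\tau_e^{\row}$. (A summand with an empty argument is zero.)
\end{proof}

Next we show that sampling preserves the difference between any two nested descriptions. A \emph{step} is a tuple $\Theta=(A,B,A',B')$ in which $A$ and $B$ are disjoint, $A'\subseteq A$ and $B'\subseteq B$. Define
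\begin{align*}
k(\Theta)&=|A|+|B|, & d_e(\Theta)&=\kappa_e(A,B)-\kappa_e(A',B')\ge0,\\
D(\Theta)&=\sum_ed_e(\Theta), & M(\Theta)&=\max_e\frac{d_e(\Theta)}{\tau_e}.
\end{align*}

\begin{lemma}\label{lem:steps}
With probability at least $1-2/(4n-1)$, every step $\Theta$ satisfies
\begin{equation}\label{eq:step}
\Big|\sum_e(w_e-1)\,d_e(\Theta)\Big|\le\frac\eps2D(\Theta)+\frac\eps{16}\,k(\Theta)M(\Theta).
\end{equation}
\end{lemma}
\begin{proof}
Fix a step and drop it from the notation. If $M=0$, then \eqref{eq:step} is trivial. So assume $M>0$, which implies $k\ge1$.

The variables $(w_e-1)d_e$ are independent and have mean zero. They vanish when $p_e=1$. When $p_e<1$, their absolute value is at most $d_e/p_e\le b$, where $b=M/R$, and their variance is at most $d_e^2/p_e\le b\,d_e$.

Let $\lambda$ be the right-hand side of \eqref{eq:step}. Then $D\le2\lambda/\eps$, so $2bD+2b\lambda/3\le 6b\lambda/\eps$. By Bernstein's inequality, \eqref{eq:step} fails with probability at most
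\[
2\exp\Big(-\frac{\lambda^2}{2bD+2b\lambda/3}\Big)\le2\exp\Big(-\frac{\eps\lambda}{6b}\Big)\le2\exp\Big(-\frac{\eps^2Rk}{96}\Big)\le2(4n)^{-2k}.
\]
The middle inequality uses $\lambda\ge\eps kM/16$.

A step with $k(\Theta)=k$ is specified by $k$ elements, each placed in one of $A'$, $A\setminus A'$, $B'$ and $B\setminus B'$. There are at most $(4n)^k$ such steps. The total failure probability is thus at most $\sum_{k\ge1}2(4n)^{-k}=2/(4n-1)$.
\end{proof}

Assume that \eqref{eq:step} holds for all steps. All terms vanish on $\emptyset$ and $V$, so fix any other set $S$. For each integer $j$, let
\[
H_j=\{v\in V:\ell_S(v)\ge2^j\},\qquad \Theta_j=(H_j\cap S,\ H_j\setminus S,\ H_{j+1}\cap S,\ H_{j+1}\setminus S).
\]
We need three facts about these steps.

First, $H_j$ is empty for large $j$. By Lemma~\ref{lem:heavy}, $\kappa_e(H_j\cap S,H_j\setminus S)$ tends to $f_e(S)$ as $j\to-\infty$. The increments therefore telescope:
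\[
\sum_jd_e(\Theta_j)=f_e(S),\qquad\qquad\sum_jD(\Theta_j)=F(S).
\]
Second, (L2) and Lemma~\ref{lem:heavy} with $\eta=2^{j+1}$ give
\[
d_e(\Theta_j)\le f_e(S)-\kappa_e(H_{j+1}\cap S,H_{j+1}\setminus S)\le2^{j+1}\tau_e ,
\]
so $M(\Theta_j)\le2^{j+1}$. Third, Theorem~\ref{thm:chains} gives
\[
\sum_j2^jk(\Theta_j)=\sum_{v\in V}\ \sum_{j:\,2^j\le\ell_S(v)}2^j\ \le\ 2\sum_{v\in V}\ell_S(v)\ \le\ 4F(S).
\]
Summing \eqref{eq:step} over $j$ and using these three facts, we obtain
\[
\Big|\sum_ew_ef_e(S)-F(S)\Big|\le\frac\eps2F(S)+\frac\eps{16}\sum_j2^{j+1}k(\Theta_j)\le\eps F(S).
\]
Hence $w$ is a $(1\pm\eps)$-sparsifier.

\paragraph{Runtime and Number of Value Queries.} A value of $K$ takes $m$ submodular minimizations. Step 1 makes $2n$ calls to Lemma~\ref{lem:balanced}, each of which needs polynomially many values of $K$. Step 2 needs $O(n^2)$ further values of each $\kappa_e$. The time and the number of queries are therefore polynomial.

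\paragraph{Support.} The size of $w$ is a sum of independent indicators. By Lemma~\ref{lem:score}, its mean is at most $\mu=2n^2R$. By the Chernoff bound, it exceeds $2\mu=O(n^2\log n/\eps^2)$ with probability at most $e^{-\mu/3}$. Since $2/(4n-1)+e^{-\mu/3}\le1/n$, the proof is complete. \qed

\section{Impossibility of Smaller Sparsifiers}\label{sec:sparse-lb}

We now show that Theorem~\ref{thm:sparse} is optimal up to the factor $\log n$ whenever $\eps\ge n^{-1/2}$. The argument follows the usual proof that a sparse graph has large discrepancy.

\begin{theorem}\label{thm:sparse-lb}
For every $n\ge3$ there is a sum of submodular functions on $n$ elements, each depending on three elements, with the following property. For every $\eps\in(0,1/2]$, each of its $(1\pm\eps)$-sparsifiers has size $\Omega(\min\{n^3,n^2/\eps^2\})$.
\end{theorem}

\subsection{Hard Instance Construction}

Let $U,P,Q\subseteq V$ be disjoint sets of size $k=\lfloor n/3\rfloor$. For each triple $(u,p,q)\in U\times P\times Q$, include the term
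\[
f_{upq}(S)=\ind{u\in S}-\ind{\{u,p,q\}\subseteq S}.
\]
It is non-negative. It is submodular because it is a modular function minus a supermodular one.

\subsection{Proof of Theorem~\ref{thm:sparse-lb}}

Let $w$ be a $(1\pm\eps)$-sparsifier, and fix $u\in U$. Define the $k\times k$ matrix $\Delta$ by $\Delta_{pq}=w_{upq}-1$.

For $P'\subseteq P$ and $Q'\subseteq Q$, consider the set $S=\{u\}\cup(P\setminus P')\cup(Q\setminus Q')$. The terms that are non-zero on $S$ are exactly those $f_{upq}$ with $p\in P'$ or $q\in Q'$. The sum of $\Delta$ over these pairs $(p,q)$ is therefore at most $\eps k^2$ in absolute value. Apply this to $(P',\emptyset)$, $(\emptyset,Q')$ and $(P',Q')$. By inclusion--exclusion, the sum of $\Delta$ over $P'\times Q'$ is at most $3\eps k^2$ in absolute value. Consequently, $\sigma^\top\Delta\sigma'\le12\eps k^2$ for all sign vectors $\sigma$ and $\sigma'$.

Choose $\sigma'$ uniformly at random, and let $\sigma$ be the sign vector of $\Delta\sigma'$. Khintchine's inequality \cite{Szarek76} states that $\mathbb E|\langle a,\sigma'\rangle|\ge\|a\|_2/\sqrt2$ for every real vector $a$. Applying it to the rows $\Delta_p$ gives
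\begin{equation}\label{eq:rows}
\sum_{p\in P}\|\Delta_p\|_2\le12\sqrt2\,\eps k^2<17\eps k^2 .
\end{equation}

Let $s_p$ be the number of $q$ with $w_{upq}\ne0$. Taking $P'=\{p\}$ and $Q'=\emptyset$ shows that $\sum_qw_{upq}\ge k/2$. If $s_p\le k/16$, the Cauchy--Schwarz and triangle inequalities give
\[
\|\Delta_p\|_2\ge\frac{k}{2\sqrt{s_p}}-\sqrt k\ge\frac k{4\sqrt{s_p}} .
\]
Put $s=\min\{k/16,(200\eps)^{-2}\}$. Every $p$ with $s_p\le s$ then has $\|\Delta_p\|_2\ge50\eps k$. By \eqref{eq:rows}, fewer than $k/2$ elements $p$ are of this kind. So $w$ keeps at least $ks/2$ of the terms with first index $u$. Summing over $u\in U$, its size is at least $k^2s/2$. \qed

\section{Extension to Approximation Everywhere}\label{sec:everywhere}

For a single function, the loads of Definition~\ref{def:profile} already give the approximation.

\begin{theorem}\label{thm:everywhere}
There is a deterministic polynomial-time algorithm that, given value queries to a submodular function $f:2^V\to\R_{\ge0}$, outputs a $2(n+1)$-approximation $g$ of $f$. The function $g$ is submodular, is described by $O(n^2)$ numbers, and can be evaluated in time $O(n^2)$.
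\end{theorem}
\begin{proof}
We obtain a factor of $2(n-1)$ for normalized $f$. Observation~\ref{obs:normal} then gives $2(n+1)$ in general.

Compute the profiles $x$ and $y$ of the connectivity $\kappa$ of $f$. Set $g(\emptyset)=g(V)=0$, and for all other sets let
\[
g(S)=\frac12\sum_{v\in V}\ell_S(v)=\frac12\sum_{v\notin S}\max_{u\in S}x_{uv}+\frac12\sum_{u\in S}\max_{v\notin S}y_{uv}.
\]
Theorem~\ref{thm:chains} gives $g\le f$.

For the other direction, let $B$ be non-empty, let $u\notin B$, and put $\eta=\max_{v\in B}x_{uv}$. The set $L=\{v\neq u:x_{uv}\le\eta\}$ contains $B$. By Lemma~\ref{lem:balanced}, $\kappa(u,L)=\sum_{v\in L}x_{uv}\le(n-1)\eta$. The same argument applies to $y$, so
\begin{equation}\label{eq:single}
\kappa(u,B)\le(n-1)\max_{v\in B}x_{uv},\qquad\qquad\kappa(A,v)\le(n-1)\max_{u\in A}y_{uv}.
\end{equation}

Now fix $S\neq\emptyset,V$. List $S$ as $u_1,u_2,\dots$ and $V\setminus S$ as $v_1,v_2,\dots$, both in non-increasing order of load. Let $A_i=\{u_i,u_{i+1},\dots\}$ and $B_i=\{v_i,v_{i+1},\dots\}$. As long as both sets are non-empty, subadditivity and (L2) give
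\[
\kappa(A_i,B_i)\le\kappa(u_i,B_i)+\kappa(A_i,v_i)+\kappa(A_{i+1},B_{i+1}).
\]
Every $v\in B_i$ has $x_{u_iv}\le\ell_S(v)\le\ell_S(v_i)$. Every $u\in A_i$ has $y_{uv_i}\le\ell_S(u)\le\ell_S(u_i)$. By \eqref{eq:single},
\[
\kappa(A_i,B_i)-\kappa(A_{i+1},B_{i+1})\le(n-1)\big(\ell_S(v_i)+\ell_S(u_i)\big).
\]
Sum this over $i$ until one of the two sets becomes empty, at which point $\kappa$ is zero. We obtain
\[
f(S)=\kappa(A_1,B_1)\le(n-1)\sum_{v\in V}\ell_S(v)=2(n-1)\,g(S).
\]

Finally, decomposing each maximum into thresholds writes $g$ as a non-negative combination of functions of the two forms
\[
\ind{S\cap(H\cup\{v\})\neq\emptyset}-\ind{v\in S}\qquad\text{and}\qquad\ind{u\in S}-\ind{H\cup\{u\}\subseteq S}.
\]
These are cut functions of directed hyperedges, and they are submodular. Hence so is $g$.
\end{proof}

\section{Inapproximability with Value Queries}\label{sec:everywhere-lb}

The linear factor in Theorem~\ref{thm:everywhere} can be improved by at most a logarithm, whatever the running time and the form of the output.

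\begin{theorem}\label{thm:everywhere-lb}
Let $n\ge192$ and $q\ge1$. Suppose that a randomized algorithm makes at most $q$ value queries and, for every submodular $f:2^V\to\R_{\ge0}$, outputs an $\alpha$-approximation of $f$ with probability at least $2/3$. Then
\[
\alpha\ge\frac{\lfloor n/2\rfloor}{32\ln(10q)} .
\]
\end{theorem}

\subsection{Hard Instance Construction}

Let $U,W\subseteq V$ be disjoint sets of size $k=\lfloor n/2\rfloor$, and let $h=4\ln(10q)$. Draw $A^*\subseteq U$ and $B^*\subseteq W$ by including each element independently with probability $1/4$. For a set $S$, write $A=S\cap U$ and $B=W\setminus S$, and define
\[
m_1(S)=|A|,\qquad m_2(S)=h+|A\setminus A^*|+|B\setminus B^*|,\qquad m_3(S)=|B| .
\]
The two functions to be distinguished are
\[
f_0=\min\{m_1,m_3\},\qquad\qquad f_1=\min\{m_1,m_2,m_3\}.
\]

\begin{lemma}\label{lem:hard-submodular}
The functions $f_0$ and $f_1$ are non-negative and submodular.
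\end{lemma}
\begin{proof}
We use the monotone-difference argument of \cite{Lovasz83}. Each $m_i$ is non-negative and modular. As $S$ grows, $A$ grows and $B$ shrinks. Hence both
\[
m_1-m_2=|A\cap A^*|-|B\setminus B^*|-h\qquad\text{and}\qquad m_2-m_3=h+|A\setminus A^*|-|B\cap B^*|
\]
are non-decreasing in $S$. It follows that, for $i\le j$ and all sets $S,T$,
\[
m_i(S)-m_i(S\cap T)\ge m_j(S)-m_j(S\cap T)=m_j(S\cup T)-m_j(T).
\]
Let $f$ be $f_0$ or $f_1$. Given two sets, name them $S$ and $T$ so that $f(S)=m_i(S)$ and $f(T)=m_j(T)$ with $i\le j$. Then
\[
f(S)+f(T)\ge m_i(S\cap T)+m_j(S\cup T)\ge f(S\cap T)+f(S\cup T). \qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:everywhere-lb}}

We first bound the chance that a single query tells the two functions apart.

\begin{lemma}\label{lem:hidden}
For every fixed set $S$, we have $\Pr[f_1(S)\ne f_0(S)]\le e^{-h/4}$.
\end{lemma}
\begin{proof}
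Let $N=|A|+|B|$ and $\xi=|A\setminus A^*|+|B\setminus B^*|$. The variable $\xi$ is binomial with parameters $N$ and $3/4$. If $f_1(S)\ne f_0(S)$, then $h+\xi<\min\{|A|,|B|\}\le N/2$. This requires both $N>2h$ and $\xi<N/2$. By Hoeffding's inequality, its probability is at most $e^{-N/8}\le e^{-h/4}$.
\end{proof}

Run the algorithm on $f_0$ and on $f_1$ with the same random bits. The queries made on $f_0$ are independent of $(A^*,B^*)$. By Lemma~\ref{lem:hidden}, the two runs differ with probability at most $qe^{-h/4}=1/10$.

Let $S^*=A^*\cup(W\setminus B^*)$. Then $f_1(S^*)\le h$ and $f_0(S^*)=\min\{|A^*|,|B^*|\}$. By Hoeffding's inequality and $k\ge96$, we have $f_0(S^*)<k/8$ with probability at most $2e^{-k/32}\le1/10$.

Each of the two runs fails with probability at most $1/3$. The four bad events thus have total probability less than $1$. In an outcome that avoids all of them, one function $g$ is an $\alpha$-approximation of both $f_0$ and $f_1$, and
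\[
k/8\le f_0(S^*)\le\alpha\, g(S^*)\le\alpha f_1(S^*)\le\alpha h .
\]
Hence $\alpha\ge k/(8h)$, as claimed. \qed

\section{Discussion}

Up to logarithmic factors, dropping monotonicity squares the cost of compressing a submodular function. The size of a sparsifier rises from $n$ to $n^2$, and the best factor for approximation everywhere rises from $\sqrt n$ to $n$. In both problems, $2n$ chains of sets carry enough information to reach these bounds.

One logarithmic factor remains in each problem. We do not know whether $O(n^2/\eps^2)$ terms always suffice. We also do not know where the best factor for polynomially many queries lies between $n/\log n$ and $n$.

Two further questions seem natural. Theorem~\ref{thm:everywhere-lb} restricts the queries and not the output, so a description of polynomial size, built with unlimited access to $f$, might achieve a smaller factor. It would also be interesting to extend Theorem~\ref{thm:sparse} to sums of squared Lov\'asz extensions, which would give spectral sparsifiers for general submodular terms.

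\appendix
\section{Omitted Content}\label{app:omitted}

\subsection{Proof of Lemma~\ref{lem:balanced}}

Write $\rho(X\mid L)=\rho(L\cup X)-\rho(L)$, and start from $L_0=\emptyset$. While $L_{i-1}\ne W$, choose a non-empty set $X_i\subseteq W\setminus L_{i-1}$ that minimizes $\rho(X_i\mid L_{i-1})/|X_i|$, and call the minimum $\eta_i$. Set $z_v=\eta_i$ for $v\in X_i$, and put $L_i=L_{i-1}\cup X_i$. Monotonicity gives $z\ge0$.

\paragraph{Correctness.} By construction, $z(L_i)=\rho(L_i)$ for every $i$. The set $X_i\cup X_{i+1}$ was a candidate in round $i$, so
\[
\eta_i|X_i|+\eta_{i+1}|X_{i+1}|=\rho(X_i\cup X_{i+1}\mid L_{i-1})\ge\eta_i\big(|X_i|+|X_{i+1}|\big).
\]
Hence $\eta_{i+1}\ge\eta_i$, and every set $\{v:z_v\le\eta\}$ is one of the $L_i$. This proves part 2. For part 1, submodularity and the choice of $X_i$ give
\[
\rho(B)=\sum_i\rho(B\cap X_i\mid B\cap L_{i-1})\ge\sum_i\rho(B\cap X_i\mid L_{i-1})\ge\sum_i\eta_i|B\cap X_i|=z(B).
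\]

\paragraph{Complexity.} We find each $X_i$ by the discrete Newton method. Start from $X=W\setminus L_{i-1}$, and let $\theta$ be its ratio. Minimize the submodular function $\phi_\theta(Y)=\rho(Y\mid L_{i-1})-\theta|Y|$ over $Y\subseteq W\setminus L_{i-1}$. If the minimum is $0$, then $X$ has the least ratio. Otherwise, replace $X$ by a minimizer, which has a smaller ratio, and repeat.

Suppose that $X$ minimizes $\phi_\theta$ and has ratio $\theta'<\theta$, and that the next set is $X'$. Then $\phi_{\theta'}(X')<0=\phi_{\theta'}(X)$ and $\phi_\theta(X')\ge\phi_\theta(X)$. Subtracting gives $(\theta-\theta')(|X'|-|X|)<0$, so the sets strictly shrink. Each round therefore takes $O(|W|)$ submodular minimizations, and there are at most $|W|$ rounds. \qed

\end{document}
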